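\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\rk}{\operatorname{rk}}

\title{Taut foliations on non-L-spaces of Heegaard genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a closed irreducible three-manifold of Heegaard genus two, such as the double branched cover of a prime three-bridge knot. We show that $Y$ admits a co-orientable taut foliation if and only if it is not a Heegaard Floer L-space. The foliation is extracted from the Floer homology of $Y\#{-Y}$. As a consequence, a manifold of genus two that is finitely covered by an L-space is an L-space.
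\end{abstract}

\maketitle

\section{Introduction}

The Heegaard Floer homology of Ozsv\'ath and Szab\'o assigns to a closed oriented three-manifold $Y$ a vector space $\HF(Y)$ over $\F=\mathbb Z/2$. For a rational homology sphere its rank is at least $|H_1(Y)|$, and $Y$ is an \emph{L-space} when equality holds. An L-space has no co-orientable taut foliation (see Ozsv\'ath and Szab\'o~\cite{OSgenus}, Bowden~\cite{Bowden}, and Kazez and Roberts~\cite{KR}). The L-space conjecture of Boyer, Gordon and Watson~\cite{BGW} and Juh\'asz~\cite{Jsurvey} predicts that, for irreducible $Y$, three conditions are equivalent: $Y$ is not an L-space, $Y$ has a co-orientable taut foliation, and $\pi_1(Y)$ is left-orderable.

Taut foliations lift to covers, so the conjecture constrains the Floer homology of covering spaces. Hendricks~\cite{Hendricks} used localization to prove a rank inequality for the knot Floer homology of double branched covers. Further inequalities for covers and branched covers are due to Lidman and Manolescu~\cite{LM}, Large~\cite{Large}, and Hendricks, Lidman and Lipshitz~\cite{HLL}. These results support the conjecture, but they require a deck group of prime power order, and they do not produce foliations.

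We prove the conjectured equivalence between Floer homology and foliations in genus two.

\begin{theorem}\label{main}
A closed, oriented, irreducible three-manifold of Heegaard genus at most two admits a co-orientable taut foliation if and only if it is not an L-space.
\end{theorem}

This equivalence is known for graph manifolds~\cite{BC,HRRW}. It has also been studied in many families of hyperbolic manifolds, by computing the Floer homology and constructing foliations separately; see for example~\cite{Dunfield,Lyu,LN,Nie,SZ}. The closest result to ours is due to Li~\cite{Li}, who showed, following a conditional result of S.~Rasmussen, that in genus two a left order on $\pi_1(Y)$ yields a taut foliation. Our hypothesis concerns only the rank of $\HF(Y)$.

The manifolds of genus at most two are the double branched covers $\Sigma(L)$ of links with at most three bridges. We therefore have the following.

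\begin{corollary}\label{branched}
Let $L\subset S^3$ be a prime non-split link of bridge number at most three. Then $\Sigma(L)$ admits a co-orientable taut foliation if and only if
\[
\rk\HF(\Sigma(L))>\det(L).
\]
\end{corollary}

The next corollary answers, in genus two, a question of Boyer, Gordon and Watson (see~\cite{BGW,LM}). The cover may be irregular and of any degree.

\begin{corollary}\label{covers}
If a closed oriented three-manifold of Heegaard genus at most two is finitely covered by an L-space, then it is an L-space.
\end{corollary}

\begin{corollary}\label{surgery}
Let $K\subset S^3$ have tunnel number one, and let $r>0$ be a rational number with $S^3_r(K)$ irreducible. Then $S^3_r(K)$ admits a co-orientable taut foliation unless $K$ has a positive L-space surgery and $r\geq 2g(K)-1$.
\end{corollary}

Our main tool works in every genus. A \emph{levelling} of a Heegaard diagram (Definition~\ref{levelling}) is, roughly, a foliation of the associated two-complex whose leaves close up around the three-cell.

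\begin{theorem}\label{floer}
Let $Y$ be a rational homology sphere that is not an L-space. Then every Heegaard diagram for $Y$ whose regions are disks admits a levelling.
\end{theorem}

Li uses the signs of loops in a left order as instructions for splitting a branched surface, and signs of edges play a related role for Levine and Lewallen~\cite{LL} and for Dunfield~\cite{Dunfield}. We obtain such signs from Floer homology. A loop in $Y$ doubles to a knot in $Y\#{-Y}$, which divides the Floer complex into positive, zero and negative parts. By always keeping a part with nonzero homology, we can assign signs to one loop after another. The adjunction inequality makes these signs consistent around embedded disks.

The paper proceeds as follows. Section~2 collects the Floer theory we need, and Section~3 constructs the signs. Section~4 proves Theorem~\ref{floer}. From Section~5 on the genus is two. There we show that certain loops in the leaves of a levelling are essential, and in Section~6 we use this to give the levelling a unique lowest point. Section~7 builds the foliation, deduces the corollaries, and says what remains open. An appendix fixes one grading convention.

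\section{Heegaard Floer homology preliminaries}

\subsection{The adjunction inequality}

Let $J$ be an oriented link, possibly empty, in a closed oriented three-manifold. Present it by a Heegaard diagram with basepoints $\mathbf w$ and $\mathbf z$, allowing extra $w$ basepoints. A generator $\mathbf x$ determines $\mathrm{spin}^c$ structures $\mathfrak s_{\mathbf w}(\mathbf x)$ and $\mathfrak s_{\mathbf z}(\mathbf x)$, which differ by the Poincar\'e dual of $[J]$. Let $c(\mathbf x)$ be the average of their rational first Chern classes.

\begin{proposition}\label{adjunction}
Let $F$ be a closed connected oriented surface meeting $J$ transversely in $k$ points. With any twisted coefficients, the link Floer homology $\widehat{\mathit{HFL}}$ of $J$ is supported in classes satisfying
\[
|\langle c,[F]\rangle|\leq\max\{0,\,2g(F)-2+k\}.
\]
\end{proposition}

This is the usual adjunction inequality; see~\cite[Theorem~7.1]{OSprop} for $k=0$, and~\cite{OSnorm} and~\cite[Theorem~4.1]{Jpolytope} for $k>0$. The coefficients play no role, because an admissible diagram adapted to $F$ or $-F$ (as in~\cite{OSprop,Jdecomp}) has no generators in the excluded classes.

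\subsection{Modules over the torus algebra}

We use the bordered theory of Lipshitz, Ozsv\'ath and Thurston~\cite[Chapter~11]{LOT} and Zarev's extension to bordered sutured manifolds~\cite{Zarev}. The torus algebra $\mathcal A$ has idempotents $\iota_0,\iota_1$ and generators $\rho_1,\rho_3\in\iota_0\mathcal A\iota_1$ and $\rho_2\in\iota_1\mathcal A\iota_0$, with $\rho_2\rho_1=\rho_3\rho_2=0$. Set
\[
\deg\rho_1=\deg\rho_3=0,\qquad \deg\rho_2=1.
\]
A \emph{graded module} will mean a right differential $\mathcal A$--module with a compatible $\mathbb Z$--grading that the differential preserves.

Let $\mathcal H$ be the genus one diagram of a solid torus with two generators $p=p\iota_0$ and $q=q\iota_1$ and with triangular regions adjacent to $\rho_1$ and $\rho_3$. A second basepoint in either triangle presents the core of the solid torus. Blocking this basepoint, or counting it with a variable $t$, gives the modules
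\[
\begin{array}{lll}
P_1=\F\langle p,q\rangle, & p\rho_1=0, & p\rho_3=q,\\
P_3=\F\langle p,q\rangle, & p\rho_1=q, & p\rho_3=0,\\
P_t^+=\F[t]\langle p,q\rangle,\quad & p\rho_1=q,\quad & p\rho_3=tq.
\end{array}
\]
Inverting $t$ gives a module $P_t$, the invariant of the solid torus with coefficients twisted by its core. Write $P[j]$ for the module $P$ placed in degree $j$. We call
\[
P_1[j],\qquad P_t[j],\qquad P_3[j]
\]
the \emph{elementary modules} of \emph{heights} $j-\frac12$, $j$ and $j+\frac12$, respectively. The terminology is suggested by the immersed curves of~\cite{HRW}.

A solid torus whose meridian has distance one from that of $\mathcal H$ has the invariant $\F\langle x,y,z\rangle$, with $x\rho_2=y$, $y\rho_3=z$ and $\partial x=z$. Let $M$ be its graded version. It has a basis $x_j,y_j,z_j$ in each degree $j$, and
\[
x_j\rho_2=y_{j+1},\qquad y_j\rho_1=0,\qquad y_j\rho_3=z_j,\qquad \partial x_j=z_j.
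\]

The part of a graded module in a single degree is a subquotient on which $\rho_2$ acts as zero. Call a graded module \emph{positive} if each such part can be obtained from elementary modules of positive height by mapping cones, quasi-isomorphisms and increasing unions. Define \emph{negative} modules likewise.

\begin{lemma}\label{three}
Let $M_0=P_t[0]$. There are maps of graded modules $M\to M'\to M_0$ such that the cone $M_-$ of the first is negative and the cone $M_+$ of the second is positive.
\end{lemma}

\begin{proof}
Consider the inclusions $\langle q\rangle\subset P_t^+\subset P_t$. Filtering by powers of $t$ shows that $P_t^+/\langle q\rangle$ is an increasing union of iterated extensions of $P_1$, and that $P_t/P_t^+$ is an increasing union of iterated extensions of $P_3$. The degree $j$ part of $M$ has the submodule $\langle y_j,z_j\rangle\cong P_1[j]$, with quotient $\langle q\rangle[j]$. It is therefore positive for $j\geq1$ and negative for $j\leq-1$.

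Let $M'$ be zero in negative degrees, $P_t^+$ in degree zero, and equal to $M$ in positive degrees. Put $q\rho_2=y_1$, and $(t^iq)\rho_2=0$ for $i>0$. The first map is the identity in positive degrees, sends $x_0$ to $q$, and kills the remaining basis elements. In degree zero its kernel is $P_1$ and its cokernel is $P_t^+/\langle q\rangle$, so its cone is negative. The second map kills the positive degrees and includes $P_t^+$ into $P_t$, so its cone is positive.
\end{proof}

\section{Signed arcs and the Floer homology of the double}

Let $Y$ be a rational homology sphere and $Y^\circ$ the complement of an open ball. An \emph{arc system} is a finite nonempty set $A$ of disjoint, oriented, properly embedded arcs in $Y^\circ$. Let $W$ be its exterior. Then $\partial W$ consists of a punctured sphere together with one annulus for each arc. A \emph{polygon} is a properly embedded disk in $W$ whose boundary meets these annuli in spanning arcs, called its \emph{sides}.

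A \emph{sign function} is a map $\sigma\colon A\to\{+,0,-\}$. An arc of sign zero is \emph{flat}. Any other arc \emph{rises} along or against its orientation, according to its sign. A polygon is \emph{monotone} if, for some orientation of its boundary, each side is rising or flat and at least one is rising.

\begin{proposition}\label{viable}
There is a class of sign functions, called viable, which is invariant under isotopy and has the following properties.
\begin{enumerate}
\item If $Y$ is not an L-space and $W$ is a handlebody, then some nonzero sign function on $A$ is viable.
\item A viable sign function has no monotone polygon.
\item Suppose that $e\in A$ occurs exactly once as a side of some polygon, and let $\sigma$ be a sign function on $A\setminus\{e\}\neq\emptyset$. If $\sigma$ is viable, then at least one of its three extensions to $A$ is viable. If exactly one extension is viable, then $\sigma$ is viable.
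\end{enumerate}
\end{proposition}

The rest of this section defines viability and proves the proposition.

The arcs double to a link in $Y\#{-Y}$. Its exterior $E$ is the double of $W$ along the punctured sphere. On the boundary torus belonging to $e$, let $\mu_e$ be the meridian and $\lambda_e$ the double of a spanning arc. The rational first homology of $W$ relative to the punctured sphere vanishes. Doubling a relative two-chain therefore shows that $\lambda_e$ is torsion in $H_1(E)$.

Filling all the slopes $\lambda_e$ gives the double $DW$ of $W$ along its whole boundary. The cores $J_e$ of the filling tori form a basis of $H_1(DW;\mathbb Q)$. Let $F_e\in H_2(DW;\mathbb Q)$ be the dual basis, with signs given by the orientations of the arcs. The class $F_e$ has a representative that misses every filling torus except the one containing $J_e$. A polygon with sides $e_1^{\epsilon_1},\dots,e_k^{\epsilon_k}$ doubles to a sphere in the class $\sum\epsilon_iF_{e_i}$, meeting the cores once for each side.

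Regard $E$ as a bordered sutured manifold with a separate basepoint on each boundary torus. Parametrize the tori so that $\mathcal H$ fills $\lambda_e$ and the solid torus underlying $M$ fills $\mu_e$. An admissible diagram gives a bounded, finitely generated type D structure $N_A$ over $\bigotimes_{e\in A}\mathcal A$. Here we keep only the summand with one occupied arc on each torus.

A generator $\mathbf x$ of $N_A$ extends uniquely over the copies of $\mathcal H$, and so determines a $\mathrm{spin}^c$ structure $\mathfrak s(\mathbf x)$ on $DW$. Put
\[
h_e(\mathbf x)=\tfrac12\langle c_1(\mathfrak s(\mathbf x)),F_e\rangle\in\mathbb Q.
\]
Suppose that $(\bigotimes a_e)\otimes\mathbf x'$ appears in $\delta^1\mathbf x$. The boundary of the corresponding domain expresses $\mathfrak s(\mathbf x')-\mathfrak s(\mathbf x)$ as a sum of curves in the filling tori, one for each Reeb chord. The chords $\rho_1$ and $\rho_3$ contribute zero, because they bound the triangles of $\mathcal H$. The chord $\rho_2$ contributes the core. Composing a parametrization with the elliptic involution reverses this core, so we may arrange that
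\begin{equation}\label{degree}
h_e(\mathbf x')=h_e(\mathbf x)+\deg a_e.
\end{equation}
The homotopy equivalences induced by changes of diagram satisfy the same rule.

Given graded modules $O_e$ for $e\in A$, let $H_A(O)$ be the homology of the subcomplex of $(\bigotimes O_e)\boxtimes N_A$ spanned by the elements $(\bigotimes o_e)\otimes\mathbf x$ with $\deg o_e=h_e(\mathbf x)$ for all $e$. In each variable, $H_A$ respects quasi-isomorphisms and increasing unions, and takes mapping cones to exact triangles. It sees only finitely many degrees.

\begin{definition}
A sign function $\sigma$ is \emph{viable} if $H_A\big((M_{\sigma(e)})_{e\in A}\big)\neq0$.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{viable}]
We begin with (2). Suppose first that each $O_e$ is elementary, of height $\eta_e$. Let $J$ be the union of the cores $J_e$ for which $\eta_e$ is not an integer. By the pairing theorem, $H_A(O)$ is a summand of $\widehat{\mathit{HFL}}(DW,J)$, with coefficients twisted by the other cores. The class $c$ differs from $c_1(\mathfrak s(\mathbf x))$ by the duals of the components of $J$, and on this summand
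\begin{equation}\label{heights}
\tfrac12\langle c,F_e\rangle=\eta_e.
\end{equation}
The signs of the shifts by $\frac12$ are checked in the appendix.

Now suppose that $\sigma$ has a monotone polygon and that each $\eta_e$ has sign $\sigma(e)$. The polygon doubles to a sphere $F$, meeting $J$ in $k$ points, say. Each term of $\langle c,[F]\rangle=2\sum\epsilon_i\eta_{e_i}$ is nonnegative, at least one is positive, and at least $k$ of them are at least one. Thus $\langle c,[F]\rangle\geq\max\{k,1\}$, and $H_A(O)=0$ by Proposition~\ref{adjunction}. Lemma~\ref{three}, applied one variable at a time, shows that $\sigma$ is not viable.

Next we prove (3). Since $c_1$ is even on a sphere, the polygon shows that $h_e(\mathbf x)$ is an integer whenever all the other $h_{e'}(\mathbf x)$ are. Taking $O_e=M$ therefore amounts to gluing in the ungraded solid torus along $\mu_e$. The result is the bordered manifold for $A\setminus\{e\}$ with one extra basepoint, whose invariant is two copies of $N_{A\setminus\{e\}}$. The gradings $h_{e'}$ are unchanged, since $F_{e'}$ misses this solid torus. Hence
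\[
H_A(O',M)\cong H_{A\setminus\{e\}}(O')\otimes\F^2
\]
for any graded modules $O'$ on the other arcs. Apply the two exact triangles coming from Lemma~\ref{three}. If two of the groups $H_A(O',M_+)$, $H_A(O',M_0)$ and $H_A(O',M_-)$ vanish, then the third is isomorphic to $H_A(O',M)$. This gives both statements.

Finally we prove (1). Let $g=|A|$, and suppose that no nonzero sign function is viable. The same triangles give
\begin{equation}\label{collapse}
H_A(M,\dots,M)\cong H_A(M_0,\dots,M_0).
\end{equation}
We compute both sides.

The manifold $DW$ is $\#^g(S^1\times S^2)$, whose totally twisted Floer homology is $\F$, in the torsion $\mathrm{spin}^c$ structure. The cores $J_e$ span a subgroup of index $|H_1(Y)|$ in $H_1(DW)$. The Laurent ring in the $g$ variables $t$ is therefore free of rank $|H_1(Y)|$ over $\F[H_2(DW)]$. Allowing for the $g$ basepoints, the right side of~\eqref{collapse} has rank $2^{g-1}|H_1(Y)|$.

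The left side consists of $2^{g-1}$ copies of $\HF(Y\#{-Y})$, restricted to the generators on which every $h_e$ is an integer. Such generators exist, since the right side is nonzero. Suppose that the $\mathrm{spin}^c$ structures of two generators differ by $(\xi,\xi')\in H_1(Y)\oplus H_1(Y)$. Then, modulo $\mathbb Z$, their values of $h_e$ differ by the linking number of $(\xi,\xi')$ with the double of $e$. Up to sign this is $\mathrm{lk}_Y(e,\xi+\xi')$. The arcs generate $H_1(Y)$ and the linking form is nondegenerate, so these numbers all vanish exactly when $\xi'=-\xi$. The $\mathrm{spin}^c$ structures that occur thus form the graph of a bijection $\mathfrak s\mapsto\mathfrak s'$, and the left side has rank
\[
2^{g-1}\sum_{\mathfrak s}\rk\HF(Y,\mathfrak s)\cdot\rk\HF(-Y,\mathfrak s').
\]
Every rank in this sum is at least one. Equation~\eqref{collapse} forces them all to equal one, so $Y$ is an L-space.
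\end{proof}

\section{Levellings of Heegaard diagrams}

Let $(S,\boldsymbol\alpha,\boldsymbol\beta)$ be a Heegaard diagram for $Y=H_\alpha\cup H_\beta$ whose regions are disks. It gives a cell structure on $Y$. There is one vertex $v$, an edge $e$ dual to each curve $\alpha_e$, a face $D_i$ for each curve $\beta_i$, and one three-cell. The face $D_i$ is attached along the word $r_i$ read from $\beta_i$, and its corners correspond to the arcs of $\beta_i\setminus\boldsymbol\alpha$.

The boundary of the three-cell is a sphere $\Omega$. It has a vertex for each region of the diagram, an edge for each arc of $\boldsymbol\alpha\setminus\boldsymbol\beta$, and two copies $D_i^\pm$ of each face, corresponding to the two sides of $\beta_i$. If $e$ is oriented, we label the sides of $\alpha_e$ so that each copy of $e$ in $\Omega$ runs from a region on the side $\alpha_e^+$ to a region on the side $\alpha_e^-$.

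\begin{definition}\label{levelling}
A \emph{levelling} consists of the following data. Each edge $e$ is either declared \emph{flat}, or is oriented and declared \emph{rising}, and at least one edge is rising. Each rising edge carries a countable linearly ordered set $I_e$ of points, whose least and greatest elements are its two ends. Finally, there is a function $f$ from the vertices of $\Omega$ and the copies of these points to a linearly ordered set, with three properties.
\begin{itemize}
\item[(L1)] The function $f$ increases strictly along rising edges, and agrees at the two ends of a flat edge.
\item[(L2)] Start at a point $x$ and travel around $\partial D_i^\pm$, setting off up a rising edge. Then there is a point $y$ with $f(y)=f(x)$ such that $f>f(x)$ at every point passed in between. (After a full circuit we may have $y=x$.)
\item[(L3)] The point $y$ is the same for $D_i^+$ as for $D_i^-$.
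\end{itemize}
The chord of $D_i$ from $x$ to $y$ is called a \emph{return arc}.
\end{definition}

The boundary intervals spanned by two return arcs are nested or have disjoint interiors, so return arcs can be drawn without crossings.

\begin{proof}[Proof of Theorem~\ref{floer}]
A \emph{state} is a finite graph $G$, made of the subdivided one-skeleton and some noncrossing chords in the faces, together with a spanning tree $T$ and a viable sign function on the remaining edges. Those edges are regarded as an arc system in the complement of a ball neighborhood of $T$. Edges of $T$ count as flat.

A simple cycle in the preimage of $G$ in $\Omega$ bounds a disk in the three-cell, and this disk is a polygon. Proposition~\ref{viable} therefore gives three rules.
\begin{itemize}
\item[(R1)] The preimage of $G$ in $\Omega$ has no cycle made of rising and flat edges, other than cycles that are entirely flat.
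\item[(R2)] We may add a chord between two vertices on a face, crossing no other chord, with some sign.
\item[(R3)] We may delete a rising edge if, in some face, a path of other edges leads from its lower end to its upper end, never falling and rising at least once. We may delete a flat edge outside $T$ if a flat path of other edges in a face joins its ends.
\end{itemize}
For (R3), note that either of the other two signs on the edge would create a monotone polygon.

A state is \emph{tidy} if every chord is flat, and each original edge is either flat and undivided or has all its segments rising in the same direction. Proposition~\ref{viable}(1) supplies a tidy state with no chords and at least one rising edge.

The chords cut the faces into \emph{pieces}. A \emph{hill} is a path along the boundary of a piece that begins with a rising step, ends with a falling step, and never rises after it has fallen.

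\smallskip
\emph{Claim. Given a hill from $x$ to $x'$ in a tidy state, there is a tidy state with one more chord, running from one end of the hill to a point of the opposite slope. This point may be a new vertex. If $x'$ is joined to $x$ in the face by a path that never falls, the chord starts at $x$.}
\smallskip

Add the chord $xx'$. If it is flat we are done. Otherwise we may assume by symmetry that it falls from $x$ to $x'$; under the last hypothesis of the claim, (R1) forces this. Let $y_0,\dots,y_k=x'$ be the vertices of the hill from the start of its first falling step onward, and add all the chords $xy_j$. The chord $xy_0$ rises, by (R1). Let $xy_i$ be the first that does not rise. By (R1), the step from $y_{i-1}$ to $y_i$ is a falling segment.

If $xy_i$ is flat, use (R3) to delete the other new chords. If it falls, use (R3) to delete all the new chords except $xy_{i-1}$ and $xy_i$, and then to delete the segment $y_iy_{i-1}$. Now subdivide the position of that segment at a new point $y$, and consider the graph in which the two remaining chords are replaced by $y_iy$, $yy_{i-1}$ and a new tree edge $xy$. Contracting $xy$ recovers the two chords, so the two graphs define isotopic arc systems. The new graph is the required tidy state, and the claim is proved.

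Apply the claim to a maximal hill in a piece having at least two of them. This cuts off a piece with one maximal hill and leaves a piece with one fewer than before. After finitely many steps, every piece has at most one maximal hill.

Now take any point $x$ on a face and a direction in which the boundary rises from $x$, and suppose that no chord yet spans an interval starting at $x$ in this direction. In the adjacent piece, take the hill from $x$ to the end $x'$ of the last falling step. The rest of the boundary of the piece leads from $x'$ to $x$ without falling, so the claim provides a chord starting at $x$. All pieces still have at most one maximal hill. Repeat this, dealing with every point and direction eventually, and take the union of the resulting states.

By (R1), the rising segments define a strict partial order on the flat-connected classes of points of $\Omega$. Let $f$ be a linear extension. Each chord was added across a hill, so by induction every point in the interval it spans lies strictly above its ends. This holds in both copies of the face. The chords are therefore return arcs, and (L1)--(L3) hold.
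\end{proof}

\section{The level surface in genus two}

In Sections~5 and~6, $Y$ is an irreducible rational homology sphere of genus two with infinite fundamental group. We call the two edges $a$ and $b$, and write $y_1,y_2$ for the generators of $\pi_1(H_\beta)$ dual to $\boldsymbol\beta$.

\subsection{Minimal diagrams}

Fix a genus two splitting. In the spirit of~\cite[Section~2]{Li}, choose a diagram for it that lexicographically minimizes the pair
\[
\big(\min\{|\alpha_a\cap\boldsymbol\beta|,|\alpha_b\cap\boldsymbol\beta|\},\ |\boldsymbol\alpha\cap\boldsymbol\beta|\big).
\]
The splitting is irreducible, so the regions of any of its diagrams are disks.

\begin{lemma}\label{minimal}
This diagram has the following properties.
\begin{enumerate}
\item The words read along all four curves are cyclically reduced. In particular, the two faces of $\Omega$ along any edge are distinct.
\item Every nonseparating meridian of $H_\alpha$ has cyclically reduced length at least $\min_e|\alpha_e\cap\boldsymbol\beta|$ in $y_1,y_2$.
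\item No nonzero power of a member of a free basis of $\pi_1(H_\alpha)$ or $\pi_1(H_\beta)$ is trivial in $\pi_1(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cancelling pair of letters gives an arc of one system returning to the same side of a curve of the other. Isotopy or surgery along this arc lowers $|\boldsymbol\alpha\cap\boldsymbol\beta|$ without raising either $|\alpha_e\cap\boldsymbol\beta|$. This proves (1).

By a theorem of Zieschang~\cite{Zieschang}, the least number of intersections of a simple closed curve with a complete meridian system of a handlebody equals the least length of its cyclic word over all free bases. This gives (2).

Finally, $Y$ is aspherical, so $\pi_1(Y)$ is torsion-free. If (3) failed, the basis element itself would be trivial, and $\pi_1(Y)$ would be infinite cyclic. This contradicts $b_1(Y)=0$.
\end{proof}

Fix a levelling. By (3), each $r_i$ involves both letters. When both edges rise, call a corner a \emph{peak} if it joins $\alpha_a^-$ to $\alpha_b^-$, and a \emph{valley} if it joins $\alpha_a^+$ to $\alpha_b^+$.

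\begin{lemma}\label{bands}
Suppose that $r_1,r_2$ are cyclically reduced and both edges rise. Then there are equally many peaks and valleys, say $m\geq1$ of each. The peaks are parallel arcs in $S\setminus\boldsymbol\alpha$, ending at $m$ consecutive intersection points of each $\alpha_e$. The same holds for the valleys.
\end{lemma}

\begin{proof}
Peaks and valleys are the local maxima and minima of $f$ around the faces, so they exist and alternate. Two peaks, together with the boundary circles $\alpha_a^-$ and $\alpha_b^-$, divide the four-holed sphere $S\setminus\boldsymbol\alpha$ in two. A valley joins $\alpha_a^+$ to $\alpha_b^+$, so one of the two parts is a rectangle. As the words are reduced, it contains only peaks. The argument for valleys is the same.
\end{proof}

\subsection{The level surface}

Each point of $I_e$ other than the greatest gives a meridian disk of $H_\alpha$ transverse to $e$, which we call a \emph{vertex disk}. The disk of the least point is placed just after $v$, and is called the \emph{root} of $e$. The return arcs join these disks. In $\Omega$ they form disjoint curves on which $f$ is constant. These curves are closed, because $f$ takes each value at most once on each edge.

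Capping the curves with disks in the three-cell gives the \emph{level surface} $\Lambda$. It is a union of countably many cells, and every finite part of it embeds in $Y$, co-oriented by the rising edges. A closed component would have positive intersection number with $a$ or $b$, contrary to $b_1(Y)=0$. So each component of $\Lambda$ is an orientable surface with free fundamental group.

The \emph{floor} of $D_i$ is the cycle of return arcs and flat edges on which $f$ takes its least value on that face. Every return arc of the floor has its ends on roots.

\begin{proposition}\label{essential}
A floor arc with both ends on the same root is essential in $\Lambda$.
\end{proposition}

The band sums in the proof are those used by Li~\cite[Section~2]{Li}.

\begin{proof}
Suppose that a floor arc $\ell$, say in $D_1$, is an inessential loop at the root $o$. Its ends are intersections of $\beta_1$ with $\partial o$ of opposite signs. Join them by an arc $\gamma$ running just outside $o$. This gives a simple closed curve $\kappa\subset\Lambda\cap H_\beta$, which bounds a disk $\Delta\subset\Lambda$. There are two choices for $\gamma$. If one edge is flat, choose it so that $o\not\subset\Delta$. If both edges rise, the ends of $\ell$ are at two valleys, and we choose $\gamma$ to cross only the valleys between them.

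The curve $\kappa$ represents the word $u$ in $y_1,y_2$ read along the interior of $\gamma$. Since $y_1^{\pm1}uy_1^{\mp1}$ is a subword of a reduced word, $u\neq1$. Hence $\Delta$ contains at least one vertex disk. If both edges rise, we also have
\begin{equation}\label{short}
|u|\leq m-2<\min_e|\alpha_e\cap\boldsymbol\beta|.
\end{equation}

\emph{Step 1: we move all the vertex disks of $\Delta$ onto one edge.} We will change $\boldsymbol\alpha$, keeping $\kappa$ and $u$ fixed and keeping $r_1,r_2$ cyclically reduced.

Suppose that $\Delta$ has vertex disks on both edges. At each peak, the return arcs identify one of $I_a,I_b$ with a top part of the other. Two consecutive peaks bound a rectangle, which is a vertex of $\Omega$ with just two edges. By (L3) and Lemma~\ref{bands}, the identification is therefore the same at every peak. Name the edges so that $I_a$ consists of an initial part $I_d$ followed by a copy of $I_b$. Each vertex disk on $b$ is then joined to one on $a$ by a \emph{strip} in $\Lambda$, made of $m$ parallel return arcs and the bigons between them.

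We claim that $\kappa$ misses the strips. Suppose first that $I_d$ has more than one point. A letter $b^{\pm1}$ at a peak cannot have its lower end on the floor, since the letter on the other side of the peak descends further. So the $m$ consecutive points of $\alpha_b$ belonging to peaks avoid the two valleys at the ends of $\ell$. There are fewer than $m$ valleys between these two, so the peaks avoid all of them. The root of $a$ lies on no strip, and the claim follows. Suppose instead that $I_d$ is a single point. The loop $\ell$ lies in no strip, and the same count on $\partial o$ proves the claim.

Replace $\alpha_b$ by the band sum of $\alpha_a$ and $\alpha_b$ along the peaks, and rename $\alpha_a$ as $\alpha_d$. This substitutes $a=db$ in the words $r_i$ and cancels one pair $bb^{-1}$ at each peak. The resulting words are cyclically reduced. The new sphere $\Omega$ is obtained by subdividing the copies of $a$ and folding together the two copies of $b$ at each peak. The function $f$ descends to a levelling, in which $d$ is flat if $I_d$ is a single point.

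The new level surface is the old one, with each strip and the two disks it joins regarded as one vertex disk. Thus $\Delta$ contains fewer vertex disks than before, but still at least one. If $d$ rises, the previous count shows that the valleys met by $\gamma$ survive as consecutive valleys, so the step can be repeated. If $d$ is flat, it carries no vertex disks. The process therefore ends with all the vertex disks of $\Delta$ on one edge $e$. Call the other edge $e'$.

\emph{Step 2: we derive a contradiction.} If $o$ is the only vertex disk in $\Delta$, then both original edges were rising, and $u$ is conjugate in $\pi_1(H_\beta)$ to the meridian $\alpha_e^{\pm1}$. This contradicts~\eqref{short} and Lemma~\ref{minimal}(2).

Otherwise the highest vertex disk $p$ of $\Delta$ is not $o$. The letter $e$ occurs in $r_1$ with both signs. If $e'$ is flat this follows from (L1), and if $e'$ rises it can be read from the two valleys at the ends of $\ell$. So the cyclic word $r_1$ has a subword $e(e')^ke^{-1}$ with $k\neq0$.

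This subword contains two copies of $p$. The return arc from the higher one, or from either if they are level, ends at or before the other. If it ended before, it would end on $e'$ or above $p$ on $e$, and so outside $\Delta$. But an arc from $p$ can cross $\kappa$ only just before reaching $o$, and only at a valley if both edges rise. The interior of our subword contains no valley, and contains no root if $e'$ is flat. The arc is therefore a loop at $p$ contained in $\Delta$. Across the face $D_1$ it is freely homotopic to $(e')^k$, which is thus trivial in $\pi_1(Y)$. This contradicts Lemma~\ref{minimal}(3).
\end{proof}

\section{Breaking ties at the lowest level}

We return to the minimal diagram. The aim of this section is the following.

\begin{proposition}\label{unique}
If the minimal diagram has a levelling, then it has one in which both edges rise and $f$ attains its minimum at exactly one vertex of $\Omega$.
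\end{proposition}

Draw the return arcs in $\Omega$ with their original endpoints, so that arcs ending at a corner end at a vertex. A \emph{level graph} is a component of the union of the points, return arcs and flat edges. It is a finite planar graph on which $f$ is constant. It is a \emph{pit} if no edge descends from any of its points.

Within one face, the return arcs and flat edges through a point form either the floor, or a path from both of whose ends the boundary descends. Hence a pit contains the floor of every face that it meets.

\begin{lemma}\label{pit}
There is exactly one pit. For some $i$, it meets exactly one of $D_i^+$ and $D_i^-$.
\end{lemma}

\begin{proof}
A pit exists, since $f$ has a minimum. Suppose that, for each $i$, either both or neither of $D_i^\pm$ meet pits. Call an intersection point of $\beta_i$ with a curve $\alpha_e$ \emph{low} if $e$ rises, the faces $D_i^\pm$ meet pits, and the corresponding letter has its lower end on the floor.

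Two consecutive intersection points on $\alpha_e$ give the same edge of $\Omega$. If one is low, then the lower end of that edge is in a pit, so the other is low too. Each rising edge has a low point, because the words are reduced. Thus every rising letter of $r_1$ and $r_2$ has its lower end on the floor, and the ascending and descending letters alternate. Sending rising edges to $1$ and flat edges to $0$ now gives a nonzero homomorphism $\pi_1(Y)\to\mathbb Z$, which is impossible.

So at most three of the four faces meet pits. Each pit meets at least two faces, by Lemma~\ref{minimal}(1), and no face meets two pits. The lemma follows.
\end{proof}

Number the faces so that the pit meets exactly one copy of $D_2$. Let $\Lambda_0$ be the union of the components of $\Lambda$ containing roots. Let $s$ be the part of the one-skeleton joining the roots to $v$, together with the flat edge if there is one. Let $\Phi_i\subset D_i$ be the disk beneath the floor arcs. Put
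\[
X=\Lambda_0\cup s\cup\Phi_1,\qquad Q=\pi_1(X,v).
\]

\begin{lemma}\label{group}
The group $Q$ is left-orderable. In a lift of $\Phi_1$ to the universal cover of $X$, the corners on the floor of $D_1$ are distinct points.
\end{lemma}

\begin{proof}
If there are two roots, identify their centers, which replaces $Q$ by $Q*\mathbb Z$. The fundamental group now has the form $(\Gamma*\langle s\rangle)/\langle\!\langle w\rangle\!\rangle$, where $\Gamma$ is free and
\[
w=s^{k_1}z_1\cdots s^{k_n}z_n.
\]
Here the $k_j$ are nonzero and the $z_j\in\Gamma$ are the floor arcs. If $k_j$ and $k_{j+1}$ have opposite signs, or if an edge is flat, then $z_j$ comes from a loop at a root. In that case $z_j\neq1$ by Proposition~\ref{essential}. So $w$ is cyclically reduced once each $z_j$ is written as a reduced word. By Weinbaum's theorem~\cite{Weinbaum}, no proper nonempty subword of a cyclically reduced relator is trivial in the one-relator group. The boundary of $\Phi_1$ therefore lifts to a simple closed path, which proves the second statement.

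Every finite subcomplex of $X$ embeds in $Y$. If its regular neighborhood had torsion in its fundamental group, it would have a closed summand with finite nontrivial fundamental group~\cite[Theorem~9.8]{Hempel}. This is impossible, as $Y$ is irreducible with infinite fundamental group. So $Q$ is torsion-free. Torsion-free one-relator groups are locally indicable~\cite{Brodskii,Howie}, and locally indicable groups are left-orderable~\cite{BH}.
\end{proof}

Each level graph maps to $\Lambda\cup s$, with image either inside $X$ or disjoint from it.

\begin{lemma}\label{trivial}
If a level graph $C$ maps into $X$, then $\pi_1(C)\to Q$ is trivial.
\end{lemma}

\begin{proof}
Consider a component of $\Omega\setminus C$. If it lies on the upper side of a return arc, its boundary is one of the curves capped off in $\Lambda$. Otherwise it is a copy of $\Phi_1$ or $\Phi_2$, or it contains points lower than $C$. In the last case, the level graph through its lowest point is a pit. By Lemma~\ref{pit}, there is at most one such component, and there is none if $C$ is the pit.

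The group $\pi_1(C)$ is normally generated by the boundaries of all but any one of these components. The pit has exactly one copy of $\Phi_2$ in its complement, so $\partial\Phi_2$ is trivial in $Q$. For every $C$, all the boundaries but at most one are now known to be trivial, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{unique}]
Join each vertex disk of $\Lambda_0$ to $v$ by a path in $X$, using the segments of $s$ for the roots. Each oriented return arc or flat edge then determines an element of $Q$; we take this to be $1$ for arcs outside $X$. By Lemma~\ref{trivial}, there is a function $g$ from the points of $\Omega$ to $Q$ such that each such arc or edge from $x$ to $y$ determines $g(x)^{-1}g(y)$.

Fix a left order on $Q$. For each rising edge, replace $I_e$ by the lexicographic product $I_e\times Q$, keeping only the elements $q\geq1$ over its least point and $q\leq1$ over its greatest. A flat edge determines an element $s\neq1$, by Lemma~\ref{minimal}(3). Orient it so that $s>1$, and give it the points $\{q:1\leq q\leq s\}$, attached to its initial vertex. Define
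\[
f'(x,q)=\big(f(x),\,g(x)q\big),
\]
with the lexicographic order. Then (L1) holds, with both edges rising.

To check (L2), follow the old return arcs and flat edges through a point $x$ of a face. The second coordinate of $f'$ runs monotonically through finitely many intervals of $Q$, without skipping values. It increases without bound at the start of each return arc and comes back down at its end. It decreases without bound where the boundary finally descends. So the required first return exists. It depends only on the ratios $g(x)^{-1}g(y)$ within the face, which gives (L3).

The minima of $f'$ are the vertices of the pit at which $g$ is least. Each vertex of the pit lies on at least two faces, so it is a floor corner of $D_1^+$ or $D_1^-$. By Lemma~\ref{group}, $g$ is injective on the floor corners of each of these faces. If there were two minima, they would be the two copies of one corner of $D_1$. A path joining them in the pit would then be trivial in $Q$, and hence in $\pi_1(Y)$. But this path represents a conjugate of $y_1^{\pm1}$, contrary to Lemma~\ref{minimal}(3).
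\end{proof}

\section{Construction of the foliation}

\begin{proof}[Proof of Theorem~\ref{main}]
An L-space has no co-orientable taut foliation~\cite{OSgenus,Bowden,KR}. Suppose that $Y$ is not an L-space. If $b_1(Y)>0$, Gabai's theorem~\cite{Gabai} provides the foliation. Manifolds with finite fundamental group are elliptic, by geometrization, and hence are L-spaces~\cite[Proposition~2.3]{OSlens}. We may therefore assume that $Y$ is as in Section~5. By Theorem~\ref{floer} and Proposition~\ref{unique}, its minimal diagram has a levelling with both edges rising and a unique lowest vertex $R_0$.

\emph{We first make $f$ real-valued.} Mark the finitely many points of $\Omega$ that lie in the level graph of a vertex. They cut the edges into intervals. In each face, the return arcs match these intervals in pairs, by order isomorphisms preserving $f$. Any chain of matchings from an interval to itself is thus the identity. Turn $I_a$ and $I_b$ into real intervals by inserting a unit interval between any two consecutive elements and completing. The matchings extend to homeomorphisms with the same property. Assign real numbers to the marked points in the order given by $f$, and extend over one interval in each chain. This gives a continuous real function, still called $f$, on the one-skeleton of $\Omega$, satisfying (L1)--(L3) at every point. Normalize it so that $f(R_0)=0$.

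\emph{Next we build a branched surface.} Every $\beta$ side of the region $R_0$ is a valley, so $R_0$ is a rectangle by Lemma~\ref{bands}. Its two $\beta$ sides belong to distinct faces of $\Omega$. These cannot be $D_i^+$ and $D_i^-$, since $D_i^+$ would then have two lowest corners, only one of which is at $R_0$. We may thus label them $D_1^+$ and $D_2^+$. The minimum $m_i$ of $f$ on $D_i^-$ is then positive.

Let $U_a,U_b,V_1,V_2$ be meridian disks bounded by $\alpha_a,\alpha_b,\beta_1,\beta_2$. Co-orient $S$ towards $H_\alpha$. Smooth the union of $S$ and these disks so that the cusps lie on the sides $\alpha_e^+$ and $\beta_i^+$, and delete the interior of $R_0$. The result is a co-oriented branched surface $B$, of the kind introduced by Li~\cite[Section~3]{Li}.

Before $R_0$ is deleted, the complement consists of two balls. One has an annulus as its bottom and two disks as its top. The other has two disks as its bottom and an annulus as its top. The rectangle $R_0$ is a band across both annuli. Deleting it cuts each annulus into a disk and joins the two balls. The complement of $B$ is therefore a single ball whose top and bottom are disks.

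\emph{Now we foliate a neighborhood of $B$.} Take the horizontally foliated blocks
\[
R\times[0,f(R)],\qquad U_e\times I_e,\qquad V_i\times[0,m_i],
\]
where $R$ runs over the regions other than $R_0$. An arc of $\alpha_e$ corresponds to an edge of $\Omega$ from $R$ to $R'$. Along this arc, glue $[0,f(R')]$ to $[0,f(R)]$ followed by $I_e$, using $f$ on that edge.

An arc of $\beta_i$ corresponds to a corner $c$ of $D_i$, lying between regions $R^+$ and $R^-$. Define
\[
\phi_c\colon[0,f(R^+)]\to[m_i,f(R^-)]
\]
as follows. Given $t$, travel from $c$ around $\partial D_i^+$ to the first point where $f=t$, and evaluate $f$ at the corresponding point of $D_i^-$. By (L3), this does not depend on the direction of travel and is an increasing homeomorphism. Use it to glue $[0,f(R^-)]$ to $[0,m_i]$ followed by $[0,f(R^+)]$.

The gluings are compatible at each point of $\boldsymbol\alpha\cap\boldsymbol\beta$. Indeed, if a letter rises from $c$ to $c'$, then $\phi_{c'}$ extends $\phi_c$ and matches the two copies of that letter. The blocks thus form a foliated fibered neighborhood of $B$, with its vertical boundary collapsed to a circle. The complementary ball is bounded by two disks lying in leaves. Collapsing it, so as to identify these two disks, gives a co-oriented foliation of $Y$.

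\emph{Finally, the foliation is taut.} Every leaf passes over some region $R$, at a height $t$. Follow an edge path in $\Omega$ from $R$ to $R_0$. The leaf continues at height $t$ until the path descends to that height, where it enters a block $U_e\times I_e$. A vertical interval of this block has both ends on the collapsed disk, and so can be closed up to a transverse circle. Every leaf therefore meets a closed transversal. (For the equivalence, up to isotopy, of the various notions of tautness for $C^0$ foliations, see~\cite{CKR}.)
\end{proof}

\begin{proof}[Proof of Corollary~\ref{branched}]
The bridge sphere lifts to a Heegaard surface of genus at most two, and $\Sigma(L)$ is irreducible because $L$ is prime and non-split. If $\det(L)\neq0$, then $\det(L)=|H_1(\Sigma(L))|$, so the inequality says that $\Sigma(L)$ is not an L-space. If $\det(L)=0$, then $b_1(\Sigma(L))>0$, and both conditions hold.
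\end{proof}

\begin{proof}[Proof of Corollary~\ref{covers}]
The manifold is a rational homology sphere, since its cover is. If it is reducible, it is a connected sum of two lens spaces, and hence an L-space. If it is irreducible and not an L-space, Theorem~\ref{main} gives it a co-orientable taut foliation. This lifts to the cover, which is impossible for an L-space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{surgery}]
Every surgery on $K$ has Heegaard genus at most two. By~\cite{OSrational}, $S^3_r(K)$ is an L-space exactly in the excluded case.
\end{proof}

\begin{remark}
Two parts of the L-space conjecture are not settled here. We have not shown that the fundamental groups of these manifolds are left-orderable, and we have not constructed foliations in higher genus. The restriction on the genus enters only in Sections~5--7, which use no Floer homology. By Theorem~\ref{floer}, the foliation half of the conjecture would follow in general if every irreducible rational homology sphere had a Heegaard diagram on which a levelling forces a taut foliation. We do not know whether this is so.
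\end{remark}

\section*{Appendix: The heights of $P_1$ and $P_3$}

We check the signs in~\eqref{heights}. On the summand computed by $P_1[j]$ or $P_3[j]$ we have $\frac12\langle c_1(\mathfrak s_{\mathbf w}),F_e\rangle=j$, and hence $\frac12\langle c,F_e\rangle=j\pm\frac12$. Given the convention~\eqref{degree}, each sign depends only on the position of the second basepoint in $\mathcal H$. It can therefore be found from one example.

By~\cite[Theorem~11.26]{LOT}, the exterior of the right-handed trefoil with framing $-1$ has the type D structure
\begin{align*}
\delta^1x_0&=\rho_1u_1, & \delta^1x_1&=\rho_1v_1+\rho_3v_2, & \delta^1x_2&=\rho_{123}v_1+\rho_3u_3,\\
\delta^1v_2&=\rho_2x_0, & \delta^1u_2&=\rho_{23}u_1, & \delta^1u_3&=\rho_{23}u_2.
\end{align*}
Here $\mathcal H$ fills the Seifert longitude. Equation~\eqref{degree} places the generators in three consecutive degrees:
\[
\{x_2,u_3\},\qquad\{x_1,v_1,v_2,u_2\},\qquad\{x_0,u_1\}.
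\]
The Floer homology of the zero-surgery comes from the middle set, so these degrees are $-1$, $0$ and $1$.

Pairing with $P_1[1]$ kills the only arrow in degree $1$, and pairing with $P_3[-1]$ kills the only arrow in degree $-1$. Both pairings thus have nonzero homology. The capped Seifert surface $F$ is a torus meeting the core once, so Proposition~\ref{adjunction} gives $|\frac12\langle c,[F]\rangle|\leq\frac12$ in both cases. It follows that $P_1[j]$ has height $j-\frac12$ and $P_3[j]$ has height $j+\frac12$.

\end{document}
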